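# Submodular $k$-partition is solvable in polynomial time for every fixed $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a value oracle for a submodular function $f$ on an $n$-element set, the submodular $k$-partition problem asks for a partition into $k$ nonempty parts that minimizes the sum of their values. Polynomial-time algorithms were known for $k\le5$, and for $k\le6$ when $f$ is symmetric. We give a deterministic algorithm with running time $n^{O(k^3\log^2k)}$ for every $k$ and every submodular function. The algorithm also allows fixed lower bounds on the sizes of the parts.

## 1. Introduction

A function $f:2^V\to\mathbb R$ is *submodular* if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$. It is *symmetric* if $f(X)=f(V\setminus X)$ for all $X$. The *submodular $k$-partition problem*, formulated by Zhao, Nagamochi and Ibaraki [20], asks for a partition of $V$ into nonempty sets $P_1,\dots,P_k$ minimizing $\sum_i f(P_i)$. We write $n=|V|$. Oracle calls, arithmetic operations and comparisons take unit time.

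### Previous results

For graph cut functions this is the minimum $k$-cut problem. Goldschmidt and Hochbaum [7] showed that it is polynomial for fixed $k$ and NP-hard when $k$ is part of the input. Hypergraph $k$-cut is another special case [15]. For fixed $k$, Chandrasekaran, Xu and Yu [6] solved it in randomized polynomial time, and Chandrasekaran and Chekuri [4] in deterministic polynomial time.

The question motivating [4] is whether the general problem is polynomial for every fixed $k$. Queyranne announced a positive answer for symmetric functions in 1999, but the claim was retracted (see [4, 8]). Progress has come one value of $k$ at a time:

| Case | Reference |
|---|---|
| $k=2$ | submodular minimization; see Queyranne [16] |
| $k=3$ | Okumoto, Fukunaga and Nagamochi [15] |
| $k=4$ | Hirayama, Liu, Makino, Shi and Xu [11] |
| $k=5$ | Liu, Shi and Xu [14], November 2026 |
| $k=6$, symmetric $f$ | [14], with a reduction from [5] |

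A 2018 preprint [10] announces an algorithm for monotone functions and all fixed $k$. Adding a modular function makes any instance monotone, but the subsequent literature [4, 11, 14] treats the problem as open. We do not use that preprint.

### New results

**Theorem 1.** There is a deterministic algorithm that, given $2\le k\le n$ and a value oracle for a submodular function $f:2^V\to\mathbb R$, finds a minimum $k$-partition in time $n^{O(k^3\log^2k)}$.

In particular, for every fixed $k$ one can minimize over $k$-partitions in polynomial time:

- the sum of any symmetric submodular function, which establishes Queyranne's claim;
- the sum of the cut values of the parts in a hypergraph of unbounded rank (the problem Hypergraph-$k$-Partition left open in [4]);
- the sum of the ranks of the parts in a matroid.

We prove Theorem 1 in the size-constrained setting of Guiñez and Queyranne [8]. For hypergraph $k$-cut, Beideman, Chandrasekaran and Xu [2] gave a randomized algorithm in this setting.

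**Theorem 2.** Let $k\ge2$, and let $\ell_1,\dots,\ell_k$ be positive integers with sum $\sigma\le n$. For any submodular $f$, a partition $(P_1,\dots,P_k)$ minimizing $\sum_i f(P_i)$ subject to $|P_i|\ge\ell_i$ for all $i$ can be found deterministically in time $n^{O(k^2\sigma\log^2\sigma)}$.

Theorem 1 is the case $\ell_1=\dots=\ell_k=1$.

### Idea of the proof

It suffices to list polynomially many sets, one of which is a nontrivial union of parts of an optimal partition. We can then recurse on that set and on its complement.

The algorithms in [4, 7, 13] recover such a set as a minimum cut between small terminal sets. The argument in [4] is that otherwise one could uncross cheap cuts into a cheaper $k$-partition. As noted there, this uncrossing statement is false for general submodular functions.

We therefore track a second quantity alongside cut values, the *interaction* $f(X)+f(Y)-f(X\cup Y)$ of disjoint sets. For Theorem 1 the proof has three steps.

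1. The parts of an optimal partition split into two groups, with cut value $\theta$, such that parts in different groups interact by at most $\lambda$ and the normalized optimum is at least $\theta+(k-2)\lambda$ (Section 2).
2. Let $W$ be a set of $8(k-1)$ elements. Suppose every bipartition of $W$ extends to a cut of value at most $\theta$, and certain canonical sets around its two sides interact by at most $\lambda$. Then we can construct a $k$-partition of cost at most $\theta+(k-2)\lambda$, which is optimal (Section 3).
3. Otherwise, every such $W$ has a computable bipartition that cannot occur between two parts in different groups. A VC-dimension argument turns these forbidden patterns into a polynomial list of candidate splits (Section 4).

Section 5 combines the steps. We use two external results.

- **Submodular minimization** [12, 18]. A submodular function can be minimized over $\{X:A\subseteq X\subseteq B\}$ in strongly polynomial time. The minimizers are closed under intersection. The unique minimal minimizer can be found with $O(n)$ minimizations.
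- **The Sauer–Shelah lemma** [17, 19]. A family $\mathcal L$ *shatters* $Q$ if every subset of $Q$ equals $A\cap Q$ for some $A\in\mathcal L$. If a family of subsets of an $n$-set shatters no $p$-set, then it has at most $\sum_{i<p}\binom ni\le(n+1)^p$ members.

Logarithms are to base 2, and $S+u$ means $S\cup\{u\}$.

## 2. Two properties of optimal partitions

Subtracting a constant, we assume $f(\emptyset)=0$. For disjoint $X,Y\subseteq V$ put
$$I(X,Y)=f(X)+f(Y)-f(X\cup Y),\qquad g(X)=I(X,V\setminus X).$$
By submodularity, $I$ is nonnegative and monotone:
$$I(X,Y)\le I(X',Y')\quad\text{whenever }X\subseteq X',\ Y\subseteq Y',\ X'\cap Y'=\emptyset. \tag{1}$$
The function $g$ is symmetric and submodular. Applying submodularity to $X$ and $V\setminus Y$ shows that it is also *posimodular*:
$$g(X)+g(Y)\ge g(X\setminus Y)+g(Y\setminus X)\quad\text{for all }X,Y\subseteq V. \tag{2}$$
For pairwise disjoint sets define $F(X_1,\dots,X_m)=\sum_j f(X_j)-f(\bigcup_jX_j)$. Telescoping gives
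$$F(X_1,\dots,X_m)=\sum_{j=2}^m I(X_j,\,X_1\cup\dots\cup X_{j-1}). \tag{3}$$

A partition $P=(P_1,\dots,P_k)$ of $V$ is *feasible* if $|P_i|\ge\ell_i$ for all $i$. Its *cost* is $F(P)=\sum_i f(P_i)-f(V)$. An *optimal* partition is a feasible partition of minimum cost.

The first lemma is essentially known; see [4, Lemma 4.1 and the remark after it] and [15].

**Lemma 3.** Let $P$ be optimal, and let $T$ contain at least $\ell_i$ elements of each $P_i$. Then $g(X\cap P_i)\le g(X)$ for every $X\subseteq V\setminus T$ and every $i$.

*Proof.* Take $i=1$. The partition $(P_1\cup X,P_2\setminus X,\dots,P_k\setminus X)$ is feasible. Optimality of $P$, followed by submodularity, gives
$$\sum_{j\ge2}\bigl(f(P_j)-f(P_j\setminus X)\bigr)\le f(P_1\cup X)-f(P_1)\le f(X)-f(X\cap P_1).$$
Put $R_1=V\setminus X$ and $R_j=R_{j-1}\cup P_j$ for $j\ge2$. Since $R_{j-1}\cap P_j=P_j\setminus X$, submodularity gives
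$$f(R_j)-f(R_{j-1})\le f(P_j)-f(P_j\setminus X).$$
Summing over $j\ge2$ and using $R_k=V\setminus(X\cap P_1)$, we obtain
$$f\bigl(V\setminus(X\cap P_1)\bigr)-f(V\setminus X)\le f(X)-f(X\cap P_1).$$
This is the claim. ∎

The second lemma selects the split that the algorithm will look for.

**Lemma 4.** Let $P$ be a partition of $V$ into $k\ge2$ parts. There are a nonempty proper subset $J\subset[k]$ and a number $\lambda$ such that, with $A=\bigcup_{a\in J}P_a$:

- (a) $I(P_a,P_b)\le\lambda$ for all $a\in J$ and $b\notin J$;
- (b) $F(P)\ge g(A)+(k-2)\lambda$.

*Proof.* Give each edge $ij$ of the complete graph on $[k]$ the weight $I(P_i,P_j)$. Take a maximum-weight spanning tree and delete a lightest edge of it. Let $\lambda$ be the weight of this edge, and let $J$ be the vertex set of one of the two resulting subtrees. Maximality of the tree gives (a).

For (b), note that
$$F(P)=g(A)+F(P_a:a\in J)+F(P_b:b\notin J).$$
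Order $J$ so that every vertex except the first has an earlier neighbor in its subtree. Every tree edge has weight at least $\lambda$, so (1) and (3) give $F(P_a:a\in J)\ge(|J|-1)\lambda$. Likewise, $F(P_b:b\notin J)\ge(k-|J|-1)\lambda$. ∎

## 3. The uncrossing lemma

Throughout this section, fix an integer $r\ge1$ and disjoint sets $T,W\subseteq V$ with $|W|=8r$.

For $S\subseteq W$, call $X\subseteq V$ an *$S$-set* if $X\cap(T\cup W)=S$. In particular, $S$-sets avoid $T$. Let $\kappa(S)$ be the minimum of $g$ over all $S$-sets, and let $C(S)$ be the unique minimal $S$-set attaining it. Let $\kappa_j$ be the average of $\kappa(S)$ over the $j$-element subsets of $W$, and put $\Delta_j=\kappa_{j+1}-\kappa_j$.

**Lemma 5.** Let $S,S'\subseteq W$.

- (a) If $S\subseteq S'$, then $C(S)\subseteq C(S')$.
- (b) If $S\cap S'=\emptyset$, then $C(S)\cap C(S')=\emptyset$.
- (c) $\Delta_0\ge\Delta_1\ge\dots\ge\Delta_{4r-1}\ge0$.

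*Proof.* Write $C=C(S)$ and $C'=C(S')$. Then $C\cap C'$ is an $(S\cap S')$-set, and the same holds for unions and differences. Hence
$$\kappa(S)+\kappa(S')\ge g(C\cap C')+g(C\cup C')\ge\kappa(S\cap S')+\kappa(S\cup S'), \tag{4}$$
$$\kappa(S)+\kappa(S')\ge g(C\setminus C')+g(C'\setminus C)\ge\kappa(S\setminus S')+\kappa(S'\setminus S). \tag{5}$$

If $S\subseteq S'$, equality holds throughout (4). So $C\cap C'$ is a minimizing $S$-set, and minimality of $C$ gives (a).

If $S\cap S'=\emptyset$, equality holds throughout (5). So $C\setminus C'$ is a minimizing $S$-set, which gives (b).

For (c), average (4) over all pairs of $(j+1)$-sets that share exactly $j$ elements. This gives $2\kappa_{j+1}\ge\kappa_j+\kappa_{j+2}$, that is, $\Delta_j\ge\Delta_{j+1}$. Averaging (5) over all pairs of $4r$-sets that share exactly one element gives $\kappa_{4r}\ge\kappa_{4r-1}$. ∎

By Lemma 5(b) we may define
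$$\nu=\max_{S\subseteq W}I\bigl(C(S),C(W\setminus S)\bigr).$$
The next lemma is the main step. It produces $r$ disjoint sets whose union is a cheap cut and whose interactions are bounded by $\nu$.

**Lemma 6.** There are an $r$-element set $U\subseteq W$ and pairwise disjoint nonempty sets $Y_u\subseteq V\setminus T$, $u\in U$, such that, writing $Y_L=\bigcup_{u\in L}Y_u$:

- (a) $g(Y_U)\le\kappa_{4r}$;
- (b) $I(Y_L,Y_{L'})\le\nu$ for all disjoint $L,L'\subseteq U$.

Such sets can be found deterministically in time $2^{O(r)}n^{O(1)}$.

*Proof.* Let $U,Z,Z'$ be pairwise disjoint subsets of $W$ with $|U|=r$ and $|Z|=|Z'|=3r$. Define
$$Y_u=C(U)\cap C(Z+u)\cap C(Z'+u)\qquad(u\in U).$$
Each $Y_u$ contains $u$ and avoids $T$. By Lemma 5(b),
$$C(Z+u)\cap C(Z'+v)=\emptyset\quad\text{for distinct }u,v\in U. \tag{6}$$
Thus the sets $Y_u$ are pairwise disjoint.

*Every triple $(U,Z,Z')$ satisfies (b).* Put $S=Z\cup L$. For $u\in L$, Lemma 5(a) gives $Y_u\subseteq C(Z+u)\subseteq C(S)$. For $v\in L'$, it gives $Y_v\subseteq C(Z'+v)\subseteq C(W\setminus S)$. Now apply (1).

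*Some triple satisfies (a).* Put
$$E=\bigcup_{u\in U}C(Z+u),\qquad E'=\bigcup_{u\in U}C(Z'+u).$$
By (6), $Y_U=C(U)\cap E\cap E'$.

Form $E$ by adding the sets $C(Z+u)$ one at a time. Each set after the first meets the union of the earlier ones in a $Z$-set, whose $g$-value is at least $\kappa(Z)$. Submodularity therefore gives
$$g(E)\le\sum_{u\in U}\kappa(Z+u)-(r-1)\kappa(Z).$$
Define
$$e(Z,U)=\sum_{u\in U}\kappa(Z+u)-(r-1)\kappa(Z)-\kappa(Z\cup U).$$
If $R$ is any $U$-set, then $R\cap E$ is a $U$-set and $R\cup E$ is a $(Z\cup U)$-set. Hence
$$g(R\cap E)\le g(R)+g(E)-g(R\cup E)\le g(R)+e(Z,U).$$
Apply this with $R=C(U)$. Then apply the same inequality for $E'$ with $R=C(U)\cap E$. The result is
$$g(Y_U)\le\kappa(U)+e(Z,U)+e(Z',U). \tag{7}$$

Now average (7) over all triples $(U,Z,Z')$. The average of $\kappa(U)$ is $\kappa_r$. Each of the other two terms has average
$$r\kappa_{3r+1}-(r-1)\kappa_{3r}-\kappa_{4r}=r\Delta_{3r}-(\kappa_{4r}-\kappa_{3r})\le r\Delta_{3r},$$
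by Lemma 5(c). Using Lemma 5(c) again, the average of $g(Y_U)$ is at most
$$\kappa_r+2r\Delta_{3r}\le\kappa_r+\sum_{j=r}^{3r-1}\Delta_j=\kappa_{3r}\le\kappa_{4r}.$$
So some triple satisfies (a).

To find one, compute $C(S)$ for all $S\subseteq W$ and try all of the at most $4^{8r}$ triples. ∎

## 4. From forbidden patterns to a short list

This section is purely combinatorial. Let $\Omega$ be a finite set and let $d\ge2$. A *rule* $\varphi$ assigns to every $d$-element set $W\subseteq\Omega$ a subset $\varphi(W)\subseteq W$. An ordered pair $(X,X')$ of disjoint subsets of $\Omega$ *avoids* $\varphi$ if no $d$-set $W$ satisfies
$$\varphi(W)\subseteq X\quad\text{and}\quad W\setminus\varphi(W)\subseteq X'.$$
This property is preserved when $X$ or $X'$ is replaced by a subset.

Fix positive integers $\alpha,\beta$. For $A\subseteq Q\subseteq\Omega$, call $A$ *admissible in $Q$* if there are partitions
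$$A=A_1\cup\dots\cup A_\alpha,\qquad Q\setminus A=B_1\cup\dots\cup B_\beta,$$
with empty classes allowed, such that every pair $(A_a,B_b)$ avoids $\varphi$. If $A$ is admissible in $\Omega$, then $A\cap Q$ is admissible in $Q$ for every $Q\subseteq\Omega$.

We want to list the admissible sets. The rule only constrains $d$-sets lying within one class from each side, so the Sauer–Shelah lemma does not apply directly. We use the disambiguation argument of Alon, Hanneke, Holzman and Moran [1], and include its proof.

A family of *partial* functions from $Q$ to $\{0,1\}$ *shatters* $D\subseteq Q$ if every total function $D\to\{0,1\}$ is the restriction of a member of the family.

**Lemma 7 (after [1]).** Let $|Q|=p$, and let $\mathcal H$ be a family of partial functions from $Q$ to $\{0,1\}$ that shatters no $d$-set. There is a family of at most $2^{d\log^2(p+1)}$ total functions on $Q$ containing an extension of every member of $\mathcal H$.

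*Proof.* For $\mathcal G\subseteq\mathcal H$, let $s(\mathcal G)$ be the number of sets shattered by $\mathcal G$. Then $s(\mathcal H)\le(p+1)^d$, and $s(\mathcal G)\ge1$ whenever $\mathcal G\neq\emptyset$.

Let $\mathcal G_{v,b}$ consist of the members of $\mathcal G$ with value $b$ at $v$. A set $D$ shattered by $\mathcal G_{v,0}$ or $\mathcal G_{v,1}$ omits $v$ and is shattered by $\mathcal G$. If both shatter $D$, then $\mathcal G$ also shatters $D+v$. Thus
$$s(\mathcal G)\ge s(\mathcal G_{v,0})+s(\mathcal G_{v,1}). \tag{8}$$

Given $h\in\mathcal H$, start with $\mathcal G=\mathcal H$ and scan $Q$ in a fixed order. At $v$, choose $b\in\{0,1\}$ maximizing $s(\mathcal G_{v,b})$, with ties resolved in favor of 0.

- If $h(v)=b$ or $h(v)$ is undefined, set $\bar h(v)=b$ and leave $\mathcal G$ unchanged.
- Otherwise, call $v$ a *mistake*, set $\bar h(v)=1-b$, and replace $\mathcal G$ by $\mathcal G_{v,1-b}$.

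The function $\bar h$ extends $h$ and is determined by the set of mistakes. Throughout the scan $h\in\mathcal G$, and by (8) each mistake at least halves $s(\mathcal G)$. So there are at most $d\log(p+1)$ mistakes. The number of possible sets of mistakes is therefore at most $(p+1)^{d\log(p+1)}$. ∎

**Lemma 8.** Suppose $|\Omega|\le n$ and $\alpha+\beta\le n$. Let $p$ be the least positive integer with $p>\alpha\beta d\log^2(p+1)$, so that
$$d<p=O\bigl(\alpha\beta d\log^2(\alpha\beta d)\bigr).$$
Given the table of $\varphi$, one can compute in time $n^{O(p)}$ a list of at most $(n+1)^p$ sets that includes every set admissible in $\Omega$.

*Proof.* We first show that every $p$-set $Q\subseteq\Omega$ has fewer than $2^p$ admissible subsets.

View each avoiding pair $(X,X')$ of subsets of $Q$ as the partial function that is 1 on $X$, 0 on $X'$, and undefined elsewhere. These functions shatter no $d$-set $W$, because the indicator of $\varphi(W)$ does not occur on $W$. By Lemma 7, there is a family $\mathcal K$ of at most $2^{d\log^2(p+1)}$ subsets of $Q$ such that, for each avoiding pair $(X,X')$, some member of $\mathcal K$ contains $X$ and misses $X'$.

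Let $A$ be admissible in $Q$, with classes $A_a$ and $B_b$. Choose $K_{ab}\in\mathcal K$ containing $A_a$ and missing $B_b$. Then $A_a\subseteq\bigcap_bK_{ab}\subseteq A$, so
$$A=\bigcup_{a=1}^{\alpha}\bigcap_{b=1}^{\beta}K_{ab}.$$
Hence $Q$ has at most $|\mathcal K|^{\alpha\beta}<2^p$ admissible subsets.

Now order $\Omega$, and let $\Omega_j$ consist of its first $j$ elements. Define
$$\mathcal L_j=\{A\subseteq\Omega_j:\ A\cap Q\text{ is admissible in }Q\text{ for every }p\text{-set }Q\subseteq\Omega_j\}.$$
This family shatters no $p$-set, so $|\mathcal L_j|\le(n+1)^p$. The last family $\mathcal L_{|\Omega|}$ includes every set admissible in $\Omega$.

We compute these families in order, starting from $\mathcal L_0=\{\emptyset\}$. If $A\in\mathcal L_j$, then $A\cap\Omega_{j-1}\in\mathcal L_{j-1}$. So it suffices to test the two extensions of each member of $\mathcal L_{j-1}$. A test examines at most $n^p$ sets $Q$. For each $Q$ it tries at most $(\alpha+\beta)^p$ assignments of elements to classes, checking all $d$-subsets of $Q$. The total time is $n^{O(p)}$. ∎

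Extending prefixes under excluded patterns is a standard device in the study of approximable sets [3]. Extremal set theory was previously applied to graph $k$-cut by Gupta, Lee and Li [9].

## 5. Proof of Theorem 2

### The algorithm

If $k=1$, return the partition $(V)$. Otherwise put $r=\sigma-1$ and $d=8r$. Carry out the following steps for every triple $(T,T_0,J)$ with
$$T_0\subseteq T\subseteq V,\qquad |T|=\sigma,\qquad\emptyset\ne J\subsetneq[k].$$

**Step 1: local data.** For each $d$-set $W\subseteq V\setminus T$, let $C_W(\cdot)$ denote the sets of Section 3 for $T$ and $W$. For every $S\subseteq W$ compute
$$\mu(W,S)=\min\{g(X):X\cap(T\cup W)=T_0\cup S\},$$
$$\nu(W,S)=I\bigl(C_W(S),C_W(W\setminus S)\bigr).$$
Let $\mu(W)$ and $\nu(W)$ be the respective maxima over $S\subseteq W$.

**Step 2: direct candidates.** For each such $W$, compute the $r$ sets of Lemma 6. Since $r\ge\ell_1+\dots+\ell_{k-1}$, we can partition their index set $U$ into $L_1,\dots,L_{k-1}$ with $|L_i|\ge\ell_i$. Record the partition
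$$\Pi_W=(Y_{L_1},\dots,Y_{L_{k-1}},\,V\setminus Y_U).$$
It is feasible, because the sets $Y_u$ are nonempty and disjoint and the last part contains $T$.

**Step 3: candidate splits.** Let $\Theta$ consist of $-\infty$ and all the values $\mu(W)$. For each $\theta\in\Theta$, define a rule on $\Omega=V\setminus T$ by
$$\varphi_\theta(W)=\begin{cases}\text{a set }S\text{ maximizing }\mu(W,S)&\text{if }\mu(W)>\theta,\\ \text{a set }S\text{ maximizing }\nu(W,S)&\text{if }\mu(W)\le\theta.\end{cases}$$
Compute the list of Lemma 8 for $\varphi_\theta$, with $\alpha=|J|$ and $\beta=k-|J|$.

**Step 4: recursion.** For every set $A'$ in these lists, put $A=A'\cup T_0$. Skip $A$ unless $|A|\ge\sum_{a\in J}\ell_a$ and $|V\setminus A|\ge\sum_{b\notin J}\ell_b$. Recursively solve the problem for $f$ restricted to $A$ with bounds $(\ell_a)_{a\in J}$, and for $f$ restricted to $V\setminus A$ with bounds $(\ell_b)_{b\notin J}$. Record the combined partition.

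Return a recorded partition of minimum cost.

### The cost of the direct candidates

**Lemma 9.** For every triple $(T,T_0,J)$ and every $d$-set $W\subseteq V\setminus T$,
$$F(\Pi_W)\le\mu(W)+(k-2)\nu(W).$$

*Proof.* For $S\subseteq W$, let $X$ and $X'$ attain $\mu(W,S)$ and $\mu(W,W\setminus S)$. Both meet $T$ in exactly $T_0$. So $X\setminus X'$ is an $S$-set and $X'\setminus X$ is a $(W\setminus S)$-set. By (2),
$$\kappa(S)+\kappa(W\setminus S)\le g(X)+g(X')\le2\mu(W).$$
Averaging over $|S|=4r$ gives $\kappa_{4r}\le\mu(W)$. By (3) and Lemma 6,
$$F(\Pi_W)=g(Y_U)+\sum_{j=2}^{k-1}I\bigl(Y_{L_j},Y_{L_1\cup\dots\cup L_{j-1}}\bigr)\le\mu(W)+(k-2)\nu(W).\qquad∎$$

### Correctness

We use induction on $k$; the case $k=1$ is trivial. Every recorded partition is feasible, so it suffices to show that an optimal one is recorded.

Fix an optimal partition $P$, and take $J,\lambda,A$ from Lemma 4. Choose $T$ with $|T\cap P_i|=\ell_i$ for all $i$, and put $T_0=T\cap A$. Consider the iteration for $(T,T_0,J)$.

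If some $\Pi_W$ is optimal, we are done. Otherwise, Lemmas 9 and 4(b) give
$$\mu(W)+(k-2)\nu(W)>F(P)\ge g(A)+(k-2)\lambda \tag{9}$$
for every $d$-set $W\subseteq V\setminus T$. This holds vacuously if there are no such sets.

Let $\theta$ be the largest member of $\Theta$ that is at most $g(A)$. Then $\mu(W)>\theta$ if and only if $\mu(W)>g(A)$.

**Claim.** For all $a\in J$ and $b\notin J$, the pair $(P_a\setminus T,\,P_b\setminus T)$ avoids $\varphi_\theta$.

*Proof.* Suppose instead that $S=\varphi_\theta(W)$ satisfies $S\subseteq P_a$ and $W\setminus S\subseteq P_b$ for some $d$-set $W\subseteq V\setminus T$. Then $A\cap(T\cup W)=T_0\cup S$, so
$$\mu(W,S)\le g(A). \tag{10}$$

The set $C_W(S)\cap P_a$ is an $S$-set. By Lemma 3, its $g$-value is at most that of $C_W(S)$. Minimality of $C_W(S)$ therefore gives $C_W(S)\subseteq P_a$. In the same way, $C_W(W\setminus S)\subseteq P_b$. By (1) and Lemma 4(a),
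$$\nu(W,S)\le I(P_a,P_b)\le\lambda. \tag{11}$$

If $\mu(W)>\theta$, then $\mu(W,S)=\mu(W)>g(A)$, contradicting (10). If $\mu(W)\le\theta$, then $\mu(W)\le g(A)$, and (11) gives $\nu(W)=\nu(W,S)\le\lambda$. This contradicts (9). ∎

By the claim, the classes $P_i\setminus T$ show that $A\setminus T$ is admissible in $V\setminus T$. So $A\setminus T$ is listed in Step 3, and Step 4 recurses on $A$ and $V\setminus A$.

Restrictions of $f$ are submodular, and $(P_a)_{a\in J}$ and $(P_b)_{b\notin J}$ are feasible for the two subproblems. By induction, the combined partition costs at most $F(P)$. It is therefore optimal.

### Running time

Let $n$ and $\sigma$ refer to the original instance, so that $n\ge\sigma\ge k\ge2$. Put $M=\sigma\log^2\sigma$.

In any recursive call there are $n^{O(\sigma)}$ choices of $(T,T_0,J,\theta)$, and Steps 1 and 2 take $n^{O(\sigma)}$ time in total. Consider a choice that splits the parts into groups of $\alpha$ and $\beta$. Since $d\le8\sigma$ and $\alpha\beta d\le8\sigma^3$, the parameter of Lemma 8 is $p=O(\alpha\beta M)$. So Step 3 takes time $n^{O(\alpha\beta M)}$ and produces at most that many pairs of subproblems.

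Let $R(j)$ be the worst-case time of a call with $j$ parts. We set $R(1)=1$ by charging trivial calls to their parent. Then, for an absolute constant $c$,
$$R(j)\le\max_{\substack{\alpha+\beta=j\\ \alpha,\beta\ge1}}n^{cM\alpha\beta}\,R(\alpha)\,R(\beta).$$
Since $\binom\alpha2+\binom\beta2+\alpha\beta=\binom{\alpha+\beta}2$, induction gives
$$R(k)\le n^{cM\binom k2}=n^{O(k^2\sigma\log^2\sigma)}.$$
This proves Theorem 2, and with it Theorem 1. ∎

## 6. The exponent

In the oracle model the exponent must grow at least linearly with $k$. Let $n>k\ge2$ and $f_0(X)=|X|(n-|X|)$. The optimal $k$-partitions for $f_0$ are those with $k-1$ singleton parts. For a set $D$ of size $n-k+1$, obtain $f_D$ from $f_0$ by lowering the value at $D$ by 1.

For incomparable $X$ and $Y$, the submodular inequality for $f_0$ has slack $2|X\setminus Y||Y\setminus X|\ge2$. So $f_D$ is submodular. Its unique optimal partition consists of $D$ and $k-1$ singletons. A query reveals only whether the queried set equals $D$. Hence $\Omega\bigl(\binom n{k-1}\bigr)$ queries are necessary, even for randomized algorithms with bounded error.

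It remains open whether the running time $n^{O(k)}$, known for hypergraph $k$-cut [4], can be attained for all submodular functions.
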